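\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\proof}{\noindent{\bf Proof. }}
\newcommand{\qed}{\hfill$\Box$\bigskip}
\newcommand{\B}{\mathbb B}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\re}{\mathop{\rm Re}}
\newcommand{\im}{\mathop{\rm Im}}

\begin{document}

\title{Sharp boundary regularity of holomorphic mappings of strictly pseudoconvex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small Abstract. We prove that a proper holomorphic mapping between strictly pseudoconvex domains with $C^2$ boundaries is of class $C^{3/2}$ up to the boundary. For boundaries of class $C^{1,\alpha}$, $1/2<\alpha\le 1$, the mapping is of class $C^{1,\alpha-1/2}$. The exponents and the threshold $1/2$ are sharp.}

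\medskip
MSC: 32H40, 32H35.

Key words: strictly pseudoconvex domain, proper holomorphic mapping, boundary regularity, holomorphic vector field, maximum principle.

\section{Introduction}

How smooth is a proper holomorphic mapping of strictly pseudoconvex domains at the boundary? For $C^\infty$ boundaries and biholomorphic mappings the answer is given by Ch.~Fefferman's extension theorem \cite{F}. Boundaries of class $C^s$, $s>2$, were treated by L.~Lempert \cite{Le} and, developing the reflection method of L.~Nirenberg, S.~Webster and P.~Yang \cite{NWY}, by S.~Pinchuk and S.~Khasanov \cite{PiKh}. Y.~Khurumov \cite{Kh} showed that for $s>2$ only one half of a derivative is lost.

Much less is known for $s=2$. The classical theorem of G.~Henkin \cite{He} and S.~Pinchuk \cite{Pi1} gives the H\"older exponent $1/2$. A.~Sukhov obtained every exponent less than $1$, first when the source has a $C^{2+\varepsilon}$ boundary \cite{Su1} and then for two $C^2$ boundaries \cite{Su2}. As far as we know, this is the best result proved so far, and it leaves open even the Lipschitz continuity. According to \cite{Su2}, Khurumov announced that the loss of $1/2$ persists for $s=2$, but no detailed proof is available.

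We prove the announced statement in a stronger form and extend it below the class $C^2$. There, strict pseudoconvexity means that the domain has a uniformly strictly plurisubharmonic defining function (see Section 2).

\begin{thm}\label{Main}
Let $f:\Omega_1\to\Omega_2$ be a proper holomorphic mapping of bounded strictly pseudoconvex domains in $\C^n$, $n\ge2$.
\begin{itemize}
\item[(i)] If the domains are of class $C^{1,\alpha}$ with $1/2<\alpha\le1$, then $f$ extends to a mapping of class $C^{1,\alpha-1/2}(\overline\Omega_1)$, and $\det df\neq0$ on $\overline\Omega_1$.
\item[(ii)] If the boundaries are of class $C^2$, then $f\in C^{3/2}(\overline\Omega_1)$ and, moreover,
$$|df(z)-df(z')|=o(|z-z'|^{1/2})$$
uniformly on $\overline\Omega_1$ as $|z-z'|\to0$.
\end{itemize}
\end{thm}

Nothing in this statement can be improved, even when the source is the unit ball $\B$.

\begin{thm}\label{Sharp}
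In each of the following cases there is a biholomorphic mapping $f$ of $\B\subset\C^n$, $n\ge2$, onto a bounded strictly pseudoconvex domain $\Omega$ with the stated properties.
\begin{itemize}
\item[(a)] Given $1/2<\alpha\le1$: $\Omega$ is of class $C^{1,\alpha}$, and $df$ is not H\"older continuous with any exponent greater than $\alpha-1/2$.
\item[(b)] Given a positive increasing function $\omega(t)=o(t^{1/2})$, $t\to0$: $b\Omega$ is of class $C^2$, and the modulus of continuity of $df$ is not $O(\omega)$.
\item[(c)] $\Omega$ is of class $C^{1,1/2}$, and $df$ has no continuous extension to $\overline\B$.
\end{itemize}
\end{thm}

Thus $\alpha>1/2$ is exactly the range in which all proper mappings are $C^1$ up to the boundary. For $\alpha\le1/2$ we do not determine the best H\"older exponent of $f$ itself.

The proof has two parts. In Section 3 we show that $f$ is unbranched for every $\alpha>0$. This is due to H.~Alexander \cite{Al} for the ball and to Pinchuk \cite{Pi2} for $C^2$ boundaries; our argument is different and uses the discriminant of $f$. In Section 4 we pull back the translations of $\C^n$ by $f$ and estimate the resulting vector fields by a maximum principle. The attached discs of \cite{Su1,Su2} are not needed. The case $\alpha=1$ requires an additional step, which rests on the same reality condition at the boundary as the reflection principle of \cite{NWY,PiKh}. The examples in Section 6 are shears. To the best of our recollection such examples go back to \cite{Kh} for $s>2$, and we claim no novelty for this construction.

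\section{Terminology and notations}

We write $\D$ for the unit disc and $B(a,R)$ for a Euclidean ball. The notation $X\lesssim X'$ means $X\le CX'$ with a constant independent of the variable points, and $X\approx X'$ means $X\lesssim X'\lesssim X$. For a real function $\rho$ we put $\partial\rho(z)v=\sum\rho_{z_j}(z)v_j$, so that $d\rho(z)v=2\re\partial\rho(z)v$. A holomorphic vector field $Z$ is viewed as a holomorphic map to $\C^n$, and $Z\rho(z)=\partial\rho(z)Z(z)$.

Let $0<\alpha\le1$. A bounded domain $\Omega$ is {\it strictly pseudoconvex of class $C^{1,\alpha}$} if in a neighborhood $U$ of $b\Omega$ there is a real function $\rho$ with $\alpha$-H\"older gradient such that $\Omega\cap U=\{\rho<0\}$, $d\rho\ne0$ on $b\Omega$, and $\rho-c|z|^2$ is plurisubharmonic on $\Omega\cap U$ for some $c>0$. A strictly pseudoconvex domain with $C^2$ boundary has this property with $\alpha=1$ and $\rho\in C^2$.

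Taking a regularized maximum of $\rho$ and $\varepsilon(|z|^2-R^2)$, with $R$ large and $\varepsilon$ small, and then multiplying by a constant, we may and do assume that
$$\rho\in C^{1,\alpha}(\C^n),\qquad \Omega=\{\rho<0\},\qquad \rho-|z|^2\ \mbox{is plurisubharmonic on }\Omega .$$
On $\Omega$ we have $|\rho|\approx{\rm dist}(\cdot,b\Omega)$. The functions chosen in this way for $\Omega_1$ and $\Omega_2$ are denoted by $\rho$ and $r$.

We use two standard facts near a point $p\in b\Omega$.
\begin{itemize}
\item {\it The Hopf lemma} (see \cite{Wi} for $C^{1,\alpha}$ boundaries). A negative subharmonic function $u$ on $\Omega\cap B(p,R)$ satisfies $|u|\gtrsim|\rho|$ near $p$.
\item {\it The Hardy--Littlewood lemma.} Let $|dF|\lesssim|\rho|^{-\beta}$ in $\Omega$ near $p$. If $0\le\beta<1$, then $F$ is $(1-\beta)$-H\"older up to the boundary near $p$. If $\beta>1$, then $|F|\lesssim|\rho|^{1-\beta}$ near $p$. For $\beta\neq0,1$ the same holds with $o$ in place of $O$ in both hypothesis and conclusion.
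\end{itemize}

The next lemma is an elementary form of the plurisubharmonic estimates for the Kobayashi metric (cf.\ \cite{Si}).

\begin{lemma}\label{Disc}
A holomorphic map $h:R\D\to\Omega$ satisfies $R^2|h'(0)|^2\le\sup(\rho\circ h)-\rho(h(0))$.
\end{lemma}
\proof On the circle $|\tau|=R'<R$ the mean value of $|h|^2$ is at least $|h(0)|^2+R'^2|h'(0)|^2$. Apply the mean value inequality to the subharmonic function $\rho\circ h-|h|^2$ and let $R'\to R$. \qed

\begin{lemma}[\cite{He,Pi1}]\label{HP}
A proper holomorphic mapping $f:\Omega_1\to\Omega_2$ satisfies $|r\circ f|\approx|\rho|$ and $|df|\lesssim|\rho|^{-1/2}$. In particular, it extends continuously to $\overline\Omega_1$.
\end{lemma}
\proof For the first estimate apply the Hopf lemma to the negative plurisubharmonic functions $r\circ f$ and $\zeta\mapsto\max\{\rho(z):f(z)=\zeta\}$. For the second, apply Lemma \ref{Disc} in $\Omega_2$ to the restrictions of $f$ to linear discs of radius ${\rm dist}(z,b\Omega_1)$ centered at $z$. \qed

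The following lemma recovers a holomorphic vector field from its normal component. It is the source of the loss of $1/2$.

\begin{lemma}\label{Field}
Let $a\in\Omega$, $\delta=|\rho(a)|$, and $G=\{z\in B(a,2\sqrt\delta):|\rho(z)+\delta|<\delta/2\}$. If $Z$ is a holomorphic vector field on $G$ with $|Z\rho|\le M$, $M>0$, then $|Z(a)|\le4M\delta^{-1/2}$.
\end{lemma}
\proof Let $R\le\delta/(8M)$ be the largest radius for which the solution $h:R\D\to G$ of $h'=Z(h)$, $h(0)=a$, exists. The function $\rho\circ h$ is $2M$-Lipschitz, so $|\rho\circ h+\delta|\le\delta/4$. Lemma \ref{Disc}, applied to the disc of radius $R-|\tau|$ centered at $\tau$, gives
$$|h'(\tau)|^2\le 2M/(R-|\tau|).$$
Hence $|h-a|\le2\sqrt{2MR}\le\sqrt\delta$. Thus $h(R\D)$ is relatively compact in $G$, and $h$ continues to a larger disc. It follows that $R=\delta/(8M)$ and $|Z(a)|^2\le2M/R=16M^2/\delta$. \qed

\section{Absence of branching}

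\begin{prop}\label{Unbranched}
Let $f:\Omega_1\to\Omega_2$ be a proper holomorphic mapping of strictly pseudoconvex domains of class $C^{1,\alpha}$ in $\C^n$, where $n\ge2$ and $\alpha>0$. Then $\det df\ne0$ in $\Omega_1$.
\end{prop}

The mapping $f$ is a branched covering of some finite degree $m$; see \cite{Ch} for the facts on analytic sets used below. Suppose that its critical set $V$ is not empty, and let $A$ be an irreducible component of the hypersurface $f(V)$. We shall construct a vector field on $A$ whose existence contradicts the Hopf lemma.

\subsection{The discriminant}

The regular points of $f(V)$ lying in $A$ form a connected dense subset $A^0$ of $A$. Near a point of $A^0$ and near each of its preimages there are local coordinates $x'$ and $x$ in which $A=\{x_1'=0\}$ and $f$ has the form $x'=(x_1^{k},x_2,\dots,x_n)$. The sum $\mu=\sum(k-1)$ over the distinct preimages is positive and constant on $A^0$.

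Fix $a\in A^0$. Choose a linear function $\ell$ on $\C^n$ which separates the points of $f^{-1}(a)$ and is nonzero on the kernel of $df$ at the critical ones. Put
$$D(\zeta)=\prod_{i<j}\bigl(\ell(z^i)-\ell(z^j)\bigr)^2,$$
where $z^1,\dots,z^m$ are the preimages of $\zeta$, listed with multiplicities. This is a holomorphic function on $\Omega_2$. A preimage of $a$ with exponent $k$ contributes $k(k-1)/2$ factors of size $|x'_1|^{2/k}$. Therefore, near $a$, the function $D$ equals $(x_1')^\mu$ times a nonvanishing function. Take a constant vector $\xi$ transverse to $A$ at $a$ and set $F=\partial_\xi^{\mu-1}D$. Then $dF(a)\ne0$, and $\{F=0\}$ coincides with $A$ near $a$.

\begin{lemma}\label{Discr}
For $\zeta\in A$ and $v\in\C^n$ we have
\begin{equation}\label{dF}
|dF(\zeta)v|\lesssim|r(\zeta)|^{\alpha/(1+\alpha)}|v|+|\partial r(\zeta)v| .
\end{equation}
\end{lemma}
\proof By continuity we may assume $\zeta\in A^0$. Put $\delta=|r(\zeta)|$ and
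$$\|v\|=\delta^{-1/(1+\alpha)}|v|+\delta^{-1}|\partial r(\zeta)v|.$$
By Taylor's formula there is $c>0$, independent of $\zeta$, such that $|r(\zeta+v)+\delta|\le\delta/2$ whenever $\|v\|\le c$. We claim that
\begin{equation}\label{Dsmall}
|D(\zeta+v/2)|\lesssim\delta^\mu\qquad\mbox{for }\|v\|\le c .
\end{equation}

It suffices to consider $v$ with $\zeta+v\notin f(V)$. Let $z^i(\tau)$ be the preimages of $\zeta+\tau v$, $|\tau|<1$; they are locally holomorphic off a finite set. The functions $\psi=\sum|z^i|^2$ and $\varphi=\sum\rho(z^i)$ are continuous, and both $\psi$ and $\varphi-\psi$ are subharmonic. By Lemma \ref{HP}, $|\varphi|\lesssim\delta$. For a fixed cutoff function $\chi\ge0$ on $\D$, equal to $1$ on $\frac34\D$, we get
$$4\int_{|\tau|<3/4}\sum_i|dz^i/d\tau|^2\le\int\chi\,\Delta\psi\le\int\varphi\,\Delta\chi\lesssim\delta .$$
Consequently the analytic curve
$$\Sigma=\{(\sqrt\delta\,\tau,z):|\tau|<3/4,\ f(z)=\zeta+\tau v\}\subset\C^{n+1}$$
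has area $O(\delta)$. By Lelong's inequality, a ball of radius $\sqrt\delta/4$ centered at a point of $\Sigma$ with $|\tau|\le1/2$ contains a part of $\Sigma$ of area at least $\pi\delta/16$. Hence every connected subset of $\Sigma\cap\{|\tau|\le1/2\}$ has diameter $O(\sqrt\delta)$.

Label the $z^i(\tau)$ continuously along $0\le\tau\le1/2$. Then $|z^i(1/2)-z^i(0)|\lesssim\sqrt\delta$. The number of pairs $i<j$ with $z^i(0)=z^j(0)$ is $\sum k(k-1)/2\ge\mu$. Each such pair contributes a factor $O(\delta)$ to $D(\zeta+v/2)$, and the other factors are bounded. This proves (\ref{Dsmall}).

The Cauchy inequalities now give $|dF(\zeta)v|\lesssim\delta^\mu\|\xi\|^{\mu-1}\|v\|$. Since $\delta\|\xi\|\lesssim1$, we obtain (\ref{dF}). \qed

\subsection{Proof of Proposition \ref{Unbranched}}

We may assume $F_{\zeta_1}(a)\ne0$. The holomorphic vector field
$$Z=F_{\zeta_1}\frac{\partial}{\partial\zeta_2}-F_{\zeta_2}\frac{\partial}{\partial\zeta_1}$$
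on $\Omega_2$ satisfies $ZF=0$ and $Z(a)\ne0$. By (\ref{dF}) it is bounded on $A$. Moreover, $Zr=dF\,v$ for the vector $v=(r_{\zeta_2},-r_{\zeta_1},0,\dots,0)$, and $\partial r\,v=0$. Hence
\begin{equation}\label{Zr}
|Zr|\lesssim|r|^{\alpha/(1+\alpha)}\quad\mbox{on }A .
\end{equation}

Let $h:R\D\to\Omega_2$ be the solution of $h'=Z(h)$, $h(0)=a$, with $R$ maximal. It takes values in $A$ near the origin, hence everywhere by the identity theorem. As $h$ is bounded and nonconstant, $R$ is finite. As $h'$ is bounded, $h$ extends continuously to the closed disc, and by maximality $h(\tau_0)\in b\Omega_2$ for some $|\tau_0|=R$. By (\ref{Zr}) the gradient of $r\circ h$ tends to zero at $\tau_0$, so $r(h(t\tau_0))=o(1-t)$ as $t\uparrow1$. This contradicts the Hopf lemma for the negative subharmonic function $r\circ h$. \qed

\section{Translations and holomorphic vector fields}

This section is local. Let $\Omega_1,\Omega_2$ be strictly pseudoconvex of class $C^{1,\alpha}$ with $1/2<\alpha\le1$, and let $p\in b\Omega_1$, $q\in b\Omega_2$.

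\begin{prop}\label{Local}
Let $f$ be a homeomorphism of a neighborhood of $p$ in $\overline\Omega_1$ onto a neighborhood of $q=f(p)$ in $\overline\Omega_2$, which restricts to a biholomorphism of their parts lying in $\Omega_1$ and $\Omega_2$. Then in $\Omega_1$ near $p$ the matrices $df$ and $(df)^{-1}$ are bounded, and
$$|d^2f|\lesssim|\rho|^{\alpha-3/2}.$$
If $\rho,r\in C^2$, then $|d^2f|=o(|\rho|^{-1/2})$ as $\rho\to0$, uniformly near $p$.
\end{prop}

Put $g=f^{-1}$; the roles of $f$ and $g$ are symmetric. All estimates below hold near $p$ or $q$, in neighborhoods which we shrink finitely many times. The Hopf lemma for $r\circ f$ and $\rho\circ g$ gives $|r\circ f|\approx|\rho|$. Then Lemma \ref{Disc} shows that
\begin{equation}\label{beta}
|df|\lesssim|\rho|^{-\beta},\qquad|dg|\lesssim|r|^{-\beta}
\end{equation}
holds with $\beta=1/2$. We consider the holomorphic matrix $Y=(df)^{-1}=dg\circ f$ and the vector fields $Y_e(z)=Y(z)e$, $e\in\C^n$. The flow of $Y_e$ is $z\mapsto g(f(z)+te)$.

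\subsection{A maximum principle}

We first show that $Y_e$ is almost tangent to the level sets of $\rho$ wherever $e$ is tangent to those of $r$.

\begin{lemma}\label{Max}
Assume (\ref{beta}) with some $0\le\beta\le1/2$. Let $0<\gamma<1$ and $\gamma\le\alpha-\beta$. Then for all unit vectors $e$ and all $z\in\Omega_1$ near $p$,
$$|d\rho(z)Y_e(z)|\lesssim|dr(f(z))e|+|\rho(z)|^\gamma .$$
\end{lemma}
\proof Fix a small $R>0$ and work in $B(p,2R)$, where $|d\rho|\approx1$. Put $y=-\rho$. Let $t>0$ be small. No constant below depends on $t$ or $e$.

{\it Step 1: the flow.} Set $\phi(z)=|dr(f(z))e|+t^\alpha$. By (\ref{beta}), $f$ is $(1-\beta)$-H\"older. Since $\alpha(1-\beta)\ge\gamma$, we have
\begin{equation}\label{phi}
|\phi(z)-\phi(z')|\lesssim|z-z'|^\gamma .
\end{equation}
Also $|r(f(z)+\tau e)-r(f(z))|\lesssim t\phi(z)$ for $0\le\tau\le t$. Fix a large constant $K$ and consider the compact set
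$$E=\{z\in\Omega_1\cap\overline{B(p,R)}:\ y(z)\ge Kt\phi(z)\}.$$
For $z\in E$ the segment from $f(z)$ to $f(z)+te$ lies in $\Omega_2$, and $|r|\approx y(z)$ on it. Hence $\Phi(z)=g(f(z)+te)$ is holomorphic near $E$, and on $E$
\begin{equation}\label{Phi}
|\Phi(z)-z|\lesssim t\,y(z)^{-\beta},\qquad y(\Phi(z))\approx y(z).
\end{equation}
In particular, the function $\sigma=\rho\circ\Phi-\rho$ satisfies
\begin{equation}\label{sigma}
|\sigma|\lesssim\min(y,\ t\,y^{-\beta})\quad\mbox{on }E.
\end{equation}

{\it Step 2: an approximate mean value inequality.} Let $a\in E$ and $\delta=y(a)$. Choose a vector $\nu$ with $2\partial\rho(a)\nu=1$ and $|\nu|\lesssim1$, and consider the disc
$$z(w)=a+\kappa\delta w\nu,\qquad|w|\le1,$$
where $\kappa>0$ is a small constant. On this disc
\begin{equation}\label{y}
y(z(w))=\delta(1-\kappa\re w)+O(\delta^{1+\alpha}).
\end{equation}
We fix $\kappa$ so that $y(z(w))\ge\delta/2$ and, using (\ref{Phi}), so that $\Phi(z(w))-\kappa\delta w\nu\in\Omega_1$ whenever $z(w)\in E$. Denote by $\langle u\rangle$ the mean value of $u(z(w))$ over $|w|=1$.

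Suppose that the disc lies in $E$, and put $v(w)=\Phi(z(w))-z(w)$. Then $a+v(w)\in\Omega_1$, so $\rho(a+v(w))-\rho(a)$ is subharmonic in $w$. It differs from $\sigma(z(w))$ by
$$\int_0^1\bigl[d\rho(z(w)+\tau v(w))-d\rho(a+\tau v(w))\bigr]v(w)\,d\tau=O(\delta^\alpha\cdot t\delta^{-\beta}).$$
Therefore
\begin{equation}\label{mean}
\sigma(a)\le\langle\sigma\rangle+Ct\delta^\gamma .
\end{equation}

{\it Step 3: a barrier.} By (\ref{y}) and the strict concavity of $x^\gamma$, there is $c_0>0$ such that $\langle y^\gamma\rangle\le(1-c_0)\delta^\gamma$ for small $\delta$. By (\ref{phi}), $\phi\le\phi(a)+C_1\delta^\gamma$ on the disc. Put
$$\psi=\phi+\frac{C_1+2}{c_0}\,y^\gamma,\qquad\chi(z)=R-|z-p|,\qquad N=\frac{\beta+\gamma}{1-\gamma}.$$
Then $\psi$ is bounded, and $\langle\psi\rangle\le\psi(a)-2\delta^\gamma$ for small $\delta$. Suppose that
\begin{equation}\label{deep}
\delta^{1-\gamma}<\varepsilon\chi(a),
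\end{equation}
with $\varepsilon>0$ small. Then $\delta$ is small, the disc lies in $B(p,R)$, and $\chi^{-N}\le\chi(a)^{-N}(1+C\varepsilon\delta^\gamma)$ on it. We can thus fix $\varepsilon$ so that (\ref{deep}) implies
\begin{equation}\label{barrier}
\langle\psi\chi^{-N}\rangle\le\chi(a)^{-N}(\psi(a)-\delta^\gamma).
\end{equation}

{\it Step 4: the maximum.} Let $Q$ be the maximum of $\chi^N\sigma/(t\psi)$ on $E$, attained at a point $a$. We claim that $Q\le C$. We may assume $Q>0$, and there are three cases.

If (\ref{deep}) fails, then (\ref{sigma}) gives $Q\lesssim\chi(a)^N\delta^{-\beta-\gamma}\le\varepsilon^{-N}$.

If (\ref{deep}) holds and some point $z$ of the disc is not in $E$, then $\delta/2\le y(z)<Kt\phi(z)\lesssim t\psi(a)$. By (\ref{sigma}), $\sigma(a)\lesssim\delta\lesssim t\psi(a)$, so again $Q\le C$.

If (\ref{deep}) holds and the disc lies in $E$, then $\sigma\le Qt\psi\chi^{-N}$ on it. By (\ref{mean}) and (\ref{barrier}),
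$$Qt\chi(a)^{-N}\psi(a)=\sigma(a)\le Qt\chi(a)^{-N}(\psi(a)-\delta^\gamma)+Ct\delta^\gamma ,$$
whence $Q\le CR^N$. The claim is proved.

A fixed point $z\in\Omega_1\cap B(p,R/2)$ belongs to $E$ for all small $t$, and then $\sigma(z)/t\le C\psi(z)$. As $t\to0$, the left side tends to $d\rho(z)Y_e(z)$. Applying this to $e$ and to $-e$ proves the lemma. \qed

\subsection{Improvement of the exponent}

\begin{lemma}\label{Gain}
Under the assumptions of Lemma \ref{Max}, $|dY|\lesssim|\rho|^{\gamma-3/2}$ near $p$.
\end{lemma}
\proof Let $a\in\Omega_1$ be close to $p$, let $\delta=|\rho(a)|$, and let $e$ be a unit vector with $dr(f(a))e=0$. On a ball $B(a,c\delta)$ with a small constant $c$, Lemma \ref{Max} and (\ref{phi}) give $|\re Y_e\rho|\lesssim\delta^\gamma$. On this ball the holomorphic function $H(z)=\partial\rho(a)Y_e(z)$ differs from $Y_e\rho$ by $O(\delta^{\alpha-\beta})$. Hence $|\re H|\lesssim\delta^\gamma$, and so $|dH(a)|\lesssim\delta^{\gamma-1}$. In other words,
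$$\Bigl|\partial\rho(a)\frac{\partial Y_e}{\partial z_k}(a)\Bigr|\lesssim|\rho(a)|^{\gamma-1},\qquad k=1,\dots,n .$$
Any unit vector satisfies $dr(f(a))e=0$ after multiplication by a number of modulus one, and $Y_e$ is complex linear in $e$. So the last estimate holds for all unit $e$ and all $a$ near $p$. It remains to apply Lemma \ref{Field} to $Z=\partial Y_e/\partial z_k$. \qed

We now iterate. Fix an irrational number $\eta\in(0,\alpha-1/2)$. Suppose that (\ref{beta}) holds with $\beta=1/2-j\eta>0$ for some integer $j\ge0$; this is so for $j=0$. Then $\gamma=(j+1)\eta$ is admissible in Lemma \ref{Gain}, and $\gamma\neq1/2$.

If $\gamma<1/2$, the Hardy--Littlewood lemma gives $|Y|\lesssim|\rho|^{\gamma-1/2}$. This is the second inequality of (\ref{beta}) with $\beta=1/2-(j+1)\eta$, and the first follows by exchanging $f$ and $g$. If $\gamma>1/2$, the same argument gives (\ref{beta}) with $\beta=0$. After finitely many steps, therefore, $df$ and $Y$ are bounded. Since $df=Y^{-1}$, it follows that
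\begin{equation}\label{d2f}
|d^2f|\lesssim|dY| .
\end{equation}

If $\alpha<1$, we apply Lemma \ref{Gain} with $\beta=0$ and $\gamma=\alpha$, and Proposition \ref{Local} follows. If $\alpha=1$, we take $\gamma=3/4$ and find that $Y$ and $df$ are $1/4$-H\"older up to the boundary.

\subsection{The case $\alpha=1$}

The value $\gamma=1$ is excluded in Lemma \ref{Max}, so we estimate one more derivative instead. Fix unit vectors $e$ and $\nu$ with $\partial r(q)e\ne0$ and $\partial\rho(p)\nu\ne0$.

\begin{lemma}\label{End}
The field $Z=\partial_\nu^2Y_e$ satisfies $|Z\rho|\lesssim|\rho|^{-1}$ near $p$. If $\rho,r\in C^2$, then $|Z\rho|=o(|\rho|^{-1})$ as $\rho\to0$, uniformly near $p$.
\end{lemma}
\proof Put
$$\theta(z)=\frac{\partial\rho(z)}{\partial r(f(z))e},\qquad U=\theta Y_e .$$
The covector $\theta$ is Lipschitz on $\overline\Omega_1$ near $p$, and is of class $C^1$ there if $\rho,r\in C^2$. The function $U$ is $1/4$-H\"older. On $b\Omega_1$ we have $\partial(r\circ f)=\lambda\,\partial\rho$ with $\lambda$ real. Evaluating this on $Y_e$ gives $\lambda U=1$. Hence {\it $U$ is real on $b\Omega_1$}.

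Let $a\in\Omega_1$ be close to $p$. On the line $a+\C\nu$ choose an isometric complex affine coordinate $w$ such that $w=0$ is a point of $b\Omega_1$ on this line nearest to $a$, and $a$ has coordinate $\delta>0$. By transversality, $\delta\approx|\rho(a)|$. In a square of fixed small size centered at $0$, the domain $\Omega_1$ cuts out a set
$$S=\{\re w>k(\im w)\},\qquad k(0)=0,\quad|k'(x)|\lesssim|x| .$$
Let $\Gamma$ be the graph of $k$, oriented as a part of $bS$, and let $P=\{|w-\delta|\le\delta/2\}\subset S$. We have $|w+\delta|\approx|w|+\delta$ on $\overline S$, and $|w-\delta|\approx|w|+\delta$ outside $P$. All estimates are uniform in $a$.

Regard $\theta$, $Y_e$ and $U$ as functions of $w$, and put $W=U-U(0)$. This function is continuous on $\overline S$, locally Lipschitz in $S$ and real on $\Gamma$, and $|W|\lesssim|w|^{1/4}$. The derivative $W_{\bar w}=\theta_{\bar w}Y_e$ is bounded. With $dA$ the area element, set
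$$I=\oint_{bP}\frac{W\,dw}{(w-\delta)^3},\qquad
J_1=2i\int_{S\setminus P}\frac{W_{\bar w}\,dA}{(w-\delta)^3},\qquad
J_2=2i\int_{S}\frac{W_{\bar w}\,dA}{(w+\delta)^3}.$$
The part of $bS$ on the sides of the square contributes $O(1)$ to Stokes' formula, so
$$\int_\Gamma\frac{W\,dw}{(w-\delta)^3}=I+J_1+O(1),\qquad
\int_\Gamma\frac{W\,dw}{(w+\delta)^3}=J_2+O(1).$$
Along $\Gamma$ we have $\bar w=-w+O(|w|^2)$ and $d\bar w=-(1+O(|w|))\,dw$. Consequently
$$\frac{d\bar w}{(\bar w-\delta)^3}=(1+O(|w|))\frac{dw}{(w+\delta)^3}.$$
Since $W$ is real on $\Gamma$, the two integrals over $\Gamma$ are complex conjugate up to an error
$$O\Bigl(\int_\Gamma|w|^{5/4}(|w|+\delta)^{-3}|dw|\Bigr)=O(\delta^{-3/4}).$$
Thus $I=\overline{J_2}-J_1+O(\delta^{-3/4})$. On the other hand, Cauchy's formula for $Y_e$ gives
$$\pi i\,\theta(\delta)Y_e''(\delta)=I-J_3,\qquad
J_3=\oint_{bP}\frac{(\theta(w)-\theta(\delta))Y_e(w)}{(w-\delta)^3}\,dw .$$
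As $|\theta(\delta)Y_e''(\delta)|\approx|Z\rho(a)|$, we arrive at
$$|Z\rho(a)|\lesssim|J_1|+|J_2|+|J_3|+\delta^{-3/4}.$$
Each $J_i$ is $O(1/\delta)$, which proves the first assertion.

Now let $\rho,r\in C^2$. Then $W_{\bar w}$ is continuous on $\overline S$, with a modulus of continuity independent of $a$. After the substitution $w=\delta\tau$, dominated convergence shows that, up to terms tending to zero uniformly, $\delta J_1$ and $\delta J_2$ equal $2iW_{\bar w}(0)$ times, respectively,
$$\int_{\re\tau>0,\ |\tau-1|>1/2}\frac{dA}{(\tau-1)^3}\qquad\mbox{and}\qquad\int_{\re\tau>0}\frac{dA}{(\tau+1)^3}.$$
Both integrals vanish. Indeed, $(\tau\pm1)^{-3}$ has integral zero over every vertical line avoiding the pole, and $(\tau-1)^{-3}$ has integral zero over $\{|\tau-1|>1/2\}$ by rotation. Finally, the numerator in $J_3$ equals $c_1(w-\delta)+c_2\overline{(w-\delta)}+o(\delta)$, and the first two terms contribute zero to the integral. Hence each $J_i$ is $o(1/\delta)$. \qed

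By Lemmas \ref{End} and \ref{Field}, $|\partial_\nu^2Y_e|\lesssim|\rho|^{-3/2}$. Every second derivative of every column of $Y$ is a linear combination of finitely many such fields with admissible $e$ and $\nu$. So $|d^2Y|\lesssim|\rho|^{-3/2}$, and by the Hardy--Littlewood lemma $|dY|\lesssim|\rho|^{-1/2}$. If $\rho,r\in C^2$, these estimates hold with $o$ in place of $O$. In view of (\ref{d2f}), the proof of Proposition \ref{Local} is complete. \qed

\section{Proof of Theorem \ref{Main}}

By Lemma \ref{HP}, $f$ is continuous on $\overline\Omega_1$. By Proposition \ref{Unbranched}, it is an unbranched covering of $\Omega_2$. Let $p\in b\Omega_1$ and $q=f(p)$. Choose a neighborhood $U_2$ of $q$ such that $\Omega_2\cap U_2$ is simply connected, and a neighborhood $U_1$ of $p$ such that $\Omega_1\cap U_1$ is connected and is mapped into $U_2$. There is a holomorphic branch $g$ of $f^{-1}$ on $\Omega_2\cap U_2$ with $g\circ f={\rm id}$ on $\Omega_1\cap U_1$.

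Since $|\rho\circ g|\approx|r|$, Lemma \ref{Disc} gives $|dg|\lesssim|r|^{-1/2}$ near $q$. Thus $g$ extends continuously to the boundary near $q$, with $g(q)=p$, and the extensions of $f$ and $g$ are inverse to each other. So Proposition \ref{Local} applies at $p$.

By compactness of $b\Omega_1$, the matrix $(df)^{-1}$ is bounded and $|d^2f|\lesssim|\rho|^{\alpha-3/2}$ on $\Omega_1$. For $C^2$ boundaries, $|d^2f|=o(|\rho|^{-1/2})$. Both assertions now follow from the Hardy--Littlewood lemma applied to $df$. \qed

\section{Proof of Theorem \ref{Sharp}}

\begin{lemma}\label{Shear}
Let $1/2\le\alpha\le1$. Let $u$ be holomorphic in $\D$, with $u'$ bounded and $|u''(w)|\lesssim(1-|w|)^{\alpha-3/2}$. Then
$$f(z)=(z_1+u(z_n),z_2,\dots,z_n)$$
maps $\B$ biholomorphically onto a strictly pseudoconvex domain $\Omega$ of class $C^{1,\alpha}$. If $u''(w)=o((1-|w|)^{-1/2})$ as $|w|\to1$, then $\Omega$ is strictly pseudoconvex with $C^2$ boundary.
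\end{lemma}
\proof The mapping $f$ is a bi-Lipschitz homeomorphism of $\overline\B$ onto $\overline\Omega$. On $\Omega$ put $r=|f^{-1}|^2-1$. Its Levi form is $|d(f^{-1})v|^2\gtrsim|v|^2$, and
$$\partial r(f(z))=\bigl(\bar z_1,\dots,\bar z_{n-1},\ \bar z_n-\bar z_1u'(z_n)\bigr).$$
Since $|z_1|^2\le2(1-|z_n|)$ in $\B$, the derivatives of the right side are bounded by
$$C(1+|z_1||u''(z_n)|)\lesssim(1-|z|)^{\alpha-1}.$$
Hence $\partial r$ is $\alpha$-H\"older on $\overline\Omega$, and the formula shows that it does not vanish on $b\Omega$. Any two points of $\Omega$ are joined in $\Omega$ by a curve of length comparable to their distance. So Whitney's extension theorem \cite{Wh} extends $r$ to a $C^{1,\alpha}$ function on $\C^n$. This extension is negative on $\Omega$ and vanishes on $b\Omega$ with nonzero gradient, so it is a defining function near $b\Omega$.

The second derivatives of $r$ are polynomials in $u'(z_n)$, $\bar z_1u''(z_n)$ and their conjugates. Under the last hypothesis they extend continuously to $\overline\Omega$, and the Whitney extension can be taken of class $C^2$. \qed

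The matrix $df$ has the entry $u'(z_n)$. For (a) take $u(w)=(1-w)^{\alpha+1/2}$. For (c) take $u(w)=(1-w)^{1+i}$, whose derivative is bounded and has no limit at $w=1$.

For (b) take
$$u'(w)=\sum_{k\ge1}a_k2^{-k/2}w^{2^k},\qquad a_k=\bigl(2^{k/2}\omega(\pi2^{-k})\bigr)^{1/2}.$$
Since $a_k\to0$, we have $|u''(w)|\le\sum a_k2^{k/2}|w|^{2^k-1}=o((1-|w|)^{-1/2})$, and Lemma \ref{Shear} gives a $C^2$ boundary. Suppose that the modulus of continuity of $u'$ were $O(\omega)$. Then its Fourier coefficients on the unit circle would satisfy
$$a_k2^{-k/2}\lesssim\omega(\pi2^{-k})=a_k^22^{-k/2},$$
which is impossible because $a_k\to0$. \qed

\end{document}
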